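\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}

\title[Bernoulli convolutions at transcendental parameters]{Absolute continuity of Bernoulli convolutions at explicit transcendental parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

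\begin{document}

\begin{abstract}
We prove that the Bernoulli convolutions with parameters $\pi/4$ and $e^{-1/4}$ have $L^2$ densities, and that those with parameters $3/\pi$, $\sqrt\pi/2$ and $e^{-1/8}$ have continuous densities. More generally, $\nu_\lambda$ has an $L^2$ density for every $\lambda\in[7/9,1)$ satisfying a transcendence measure of the kind known for these constants. The arithmetic input is a logarithmic form of Pisot's theorem: if $\beta>1$ satisfies the same measure, as $e$ and $\pi$ do, then $\sum_{k<N}\|\xi\beta^k\|^2\ge c\log N$ for large $N$, uniformly in $1\le\xi\le\beta$. The difficulty is that $\beta$ might imitate Salem numbers over long ranges of scales. We show that every such range forces a second, time-reversed, contribution to the sum. An entropy argument then turns the pointwise Fourier bound into square integrability.
\end{abstract}
\maketitle
\tableofcontents

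\section{Introduction}

For $0<\lambda<1$, the Bernoulli convolution $\nu_\lambda$ is the distribution of $\sum_{j\ge0}\pm\lambda^j$, with independent fair signs. The central problem about these measures, going back to Erd\H os \cite{Erdos}, is to decide for which $\lambda>1/2$ they are absolutely continuous. Almost every parameter has this property. Yet, as far as we know, every specific number for which it has been proved is algebraic.

We treat specific transcendental numbers. Write $\mathrm M(\cdot)$ for the Mahler measure. We say that $\lambda$ \emph{satisfies} (D) if for every $M_0$ there is $C$ such that
\begin{equation}\tag{D}
 |\lambda-\eta|\ge\exp\bigl(-Cd^2\log^C(3d)\bigr)
\end{equation}
for every $d$ and every algebraic number $\eta$ of degree $d$ with $\mathrm M(\eta)\le M_0$. Such a number is transcendental.

\begin{theorem}[Main theorem]\label{thm:main}
If $\lambda\in[7/9,1)$ satisfies \textup{(D)}, then $\nu_\lambda$ is absolutely continuous with a density in $L^2(\RR)$. If moreover $\lambda^2\ge7/9$, the density is continuous.
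\end{theorem}

\begin{corollary}\label{cor:examples}
Let $a>0$ be algebraic and $b\ne0$ rational. Then $a\pi^b$ and $e^{-a}$ satisfy \textup{(D)}. In particular, $\nu_{\pi/4}$ and $\nu_{e^{-1/4}}$ have $L^2$ densities, and $\nu_{3/\pi}$, $\nu_{\sqrt\pi/2}$ and $\nu_{e^{-1/8}}$ have continuous densities.
\end{corollary}

\subsection{Previous results and a logarithmic bound}

Solomyak \cite{Solomyak} obtained an $L^2$ density for almost every $\lambda>1/2$, and Shmerkin \cite{Shmerkin} reduced the exceptional set to Hausdorff dimension zero. These theorems do not identify any parameter. The explicit examples of Garsia \cite{Garsia}, Varj\'u \cite{VarjuAC}, Kittle \cite{Kittle}, and Kittle and Kogler \cite{KKLp} are algebraic. For transcendental parameters the known results concern dimension. Breuillard and Varj\'u \cite{BV} used transcendence measures to prove $\dim\nu_\lambda=1$ for $\lambda=\log2$, $e^{-1/2}$ and $\pi/4$, and Varj\'u \cite{VarjuT} extended this to all transcendental $\lambda>1/2$. Full dimension does not by itself give a density.

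In the other direction, $\nu_{1/\beta}$ is singular when $\beta\in(1,2)$ is a Pisot number \cite{Erdos} or a quartic Salem number \cite{OpenAISalem}. For the latter, Cheng, Fang, Ma and Zhang proved that the correlation dimension \cite{CFMZ} and the Hausdorff dimension \cite{CFMZ2} are less than one. Our starting point is the construction in \cite{CFMZ}. Let $\|x\|$ denote the distance from $x$ to $\ZZ$. By repeatedly adding a delayed mirror copy of a configuration, at the price of doubling its cost, that construction gives numbers $\xi\in[1,\beta]$ and lengths $N\to\infty$ with $\sum_{k<N}\|\xi\beta^k\|^2=o(\log N)$.

It is not known whether Salem numbers can accumulate at a transcendental point. Hence one cannot rule out that $4/\pi$, say, behaves like a Salem number over many long ranges of scales. Condition (D) only prevents such a range from extending from length $n$ much beyond length $n^2$. We prove that the doubling seen in \cite{CFMZ} is unavoidable, and this exactly compensates for squaring the length.

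\begin{theorem}[Logarithmic bound]\label{thm:log}
Let $\lambda\in(0,1)$ satisfy \textup{(D)}, and put $\beta=1/\lambda$. Then
\[
 \liminf_{N\to\infty}\frac1{\log N}\min_{1\le\xi\le\beta}\ \sum_{k=0}^{N-1}\|\xi\beta^k\|^2>0.
\]
If $\lambda\ge7/9$, the lower limit is at least $0.203$.
\end{theorem}

Pisot's theorem (see \cite{Salem}) says that these sums are unbounded, with no rate. Theorem~\ref{thm:log} applies to $\beta=e$ and $\beta=\pi$. With $V(y)=-\log\cos^2(\pi y)\ge\pi^2\|y\|^2$, one has
\begin{equation}\label{eq:fourier}
 |\widehat\nu_\lambda(\xi/2)|^2=\exp\Bigl(-\sum_{k\le0}V(\xi\beta^k)\Bigr).
\end{equation}
Thus $\widehat\nu_\lambda(\xi)=O((\log|\xi|)^{-c})$ for every $\lambda\in(0,1)$ satisfying (D), with $c=1$ when $\lambda\ge7/9$. As in \cite{CFMZ}, we call the sum in \eqref{eq:fourier} the \emph{action}.

\subsection{Rests, doubling, and entropy}

Let $a_k$ be the integer nearest to $\xi\beta^k$. By Pisot's method, each nonzero Hankel determinant of $(a_k)$ contributes a definite amount to $\sum\|\xi\beta^k\|^2$ at its own scale. This leaves the ranges $[n,Kn)$, with $K$ large, on which $(a_k)$ obeys a linear recurrence at small cost. We call them \emph{rests}. The recurrence of a rest turns out to be reciprocal. Running it backwards shows that the rest is preceded by a reversed geometric progression of length about $K$. Since (D) gives $K\le n^{1+o(1)}$, the cost of this progression is known by induction, and it pays for the $\log K$ scales that were lost. A further cost at the end of each rest improves the constant to $0.203$.

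Logarithmic decay of $\widehat\nu_\lambda$ is far from square integrability, so we must also show that frequencies of small action are rare. We prove that for a random $\xi$ the entropy of $(a_k)_{k\le0}$ is at most the mean action plus a constant. Steps with substantial conditional entropy are handled by superposing many independent copies of $\xi$. The remaining steps are handled by a coding argument, which needs the inequality $0.203\,\pi^2>2$.

Several tools are borrowed. Lemma~\ref{lem:reciprocal} adapts Salem's proof that the Pisot numbers form a closed set \cite{Salem}, and the determinant estimate in Lemma~\ref{lem:separation} follows Cantor \cite{Cantor}. Section~\ref{sec:gauss} combines a correlation inequality of Regev and Stephens-Davidowitz \cite{RSD} with the idea of collecting variance from disjoint blocks of digits, which comes from the solution of the exact overlaps conjecture \cite{OpenAIDim,KKOverlaps}. Section~\ref{sec:entropy} uses the interval decomposition of Schulman's tree codes \cite{Schulman} and the Euclidean form of the Johnson bound.

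\subsection{Scope and organization}

The value $7/9$ is a limitation of the method, and we obtain no densities below it. We do not decide the case of Salem numbers of degree greater than four, nor that of transcendental numbers failing (D). No computer calculation is used.

Section~\ref{sec:prelim} collects facts on integer power series. Sections~\ref{sec:rests} and~\ref{sec:doubling} prove Theorem~\ref{thm:log}, with the numerical constant computed in Appendix~\ref{app:constant}. Sections~\ref{sec:gauss} and~\ref{sec:entropy} deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:examples}.

\section{Integer power series and Hankel determinants}\label{sec:prelim}

Throughout, $\lambda\in(0,1)$ satisfies (D) and $\beta=1/\lambda$. Positive constants $c,C$ depend only on $\lambda$ unless stated otherwise. Intervals of indices are intervals of integers. For a polynomial $\phi$ and a sequence $y$, put $(\phi*y)_k=\sum_j\phi_jy_{k-j}$. Norms and integrals of functions of $z$ refer to normalized measure on the unit circle, and $B(z)=(\lambda-z)/(1-\lambda z)$. The projection $\mathsf P_+$ onto nonnegative powers of $z$ satisfies Kolmogorov's inequality
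\begin{equation}\label{eq:kolmogorov}
 \int|\mathsf P_+g|^{1/2}\le C\|g\|_1^{1/2}.
\end{equation}

We use \emph{Cantor's theorem} \cite{Cantor}: a power series with integer coefficients that is a quotient of two bounded holomorphic functions in the unit disc is rational. This covers quotients of functions in the Hardy spaces $H^p$, $p>0$. Such a series lies in $\QQ(z)$, so it has no pole at $\lambda$.

\begin{definition}
Let $\cU_r$ be the space of real sequences $u_k=p(k)\beta^k$, $k\in\ZZ$, with $p$ a polynomial of degree less than $r$. An \emph{orbit of order $r$} is an element of $\cU_r$ with $|u_0|\ge1/3$ and $|u_k|\le2/3$ for all $k<0$. Put
\[
 E_r(N)=\min_u\sum_{0\le k<N}\|u_k\|^2,
\]
where $u$ ranges over the compact set of orbits of order $r$.
\end{definition}

We have $E_r(N)\to\infty$. Otherwise compactness gives an orbit with $\sum\|u_k\|^2<\infty$. The generating function of its nearest integers is then the sum of an $H^2$ function and a rational function with a pole at $\lambda$, contrary to Cantor's theorem. If $1\le\xi\le\beta$, a bounded shift of $(\xi\beta^k)$ is an orbit of order one, so Theorem~\ref{thm:log} follows from the same bounds for $E_1$.

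A function $A/Q\in\QQ(z)$ has \emph{rank at most $n$} if $\deg A<n$, $\deg Q\le n$ and $Q(0)\ne0$. An index $n$ is \emph{normal} for an integer sequence $(b_k)_{k\ge0}$ if $\det(b_{i+j})_{0\le i,j<n}\ne0$; the index $0$ is normal. We recall Kronecker's description of these indices. If $n<m$ are consecutive normal indices, there is a function of rank at most $n$ whose Taylor coefficients equal $b_k$ for $k<n+m-1$ but not for $k=n+m-1$. If $n$ is the last normal index, then $\sum b_kz^k$ has rank at most $n$.

\begin{lemma}\label{lem:volume}
Let $\mathsf A=\mathsf A'+\mathsf A''$ be a real matrix with $d$ rows, where $\operatorname{rank}\mathsf A'\le r\le10$ and $\|\mathsf A''\|_{\rm HS}^2\le dW$ with $W>0$. Then
\[
 \sqrt{\det\mathsf A\mathsf A^{\mathsf T}}\le C\bigl(1+W^{-1/2}\|\mathsf A\|_{\rm op}\bigr)^rW^{d/2}.
\]
\end{lemma}
\begin{proof}
The $(j+r)$th singular value of $\mathsf A$ is at most the $j$th singular value of $\mathsf A''$. Bound the first $r$ by $\|\mathsf A\|_{\rm op}$, and the product of the others by the arithmetic--geometric mean inequality.
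\end{proof}

Let $Q\in\ZZ[z]$ be primitive of degree $d\ge1$, with $Q(0)>0$. For $M\ge d$, let $\phi_M=QR$ have least $L^2$ norm among all real $R$ with $R(0)=1$ and $\deg R\le M-d$. This $R$ has no zero in the open unit disc, since reflecting such a zero and renormalizing would lower the norm.

\begin{lemma}\label{lem:multiple}
If $\mathsf A$ is a $d\times(M+1)$ integer matrix of rank $d$ whose rows satisfy the recurrence $Q*y=0$, then $\|\phi_M\|_2^{M+1-d}\le\sqrt{\det\mathsf A\mathsf A^{\mathsf T}}$.
\end{lemma}
\begin{proof}
By Gauss's lemma, the integer multiples of $Q$ of degree at most $M$ form a primitive sublattice of $\ZZ^{M+1}$. By Gram--Schmidt, its covolume is $\prod_{j=d}^M\|\phi_j\|_2\ge\|\phi_M\|_2^{M+1-d}$. The orthogonal lattice has the same covolume and contains the reversed rows of $\mathsf A$.
\end{proof}

\begin{lemma}\label{lem:reciprocal}
There is $\eps_0>0$ with the following property. Let $\rho\in\{1,2\}$, and let $Q\in\ZZ[z]$ have $Q(0)=1$, $\mathrm M(Q)\le\beta^\rho+\eps_0$, and $\rho$ zeros within $\eps_0$ of $\lambda$. Then $Q^*=\pm Q$, where $Q^*(z)=z^{\deg Q}Q(1/z)$.
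\end{lemma}
\begin{proof}
Take counterexamples $Q_j$ with $\eps_0\to0$ and $\rho$ fixed. Put $f_j=Q_j^*/Q_j\in\ZZ[[z]]$, and let $B_j$ be the Blaschke product of the zeros of $Q_j$ in the disc, with $B_j(0)>0$. Since $B_j(0)=1/\mathrm M(Q_j)$, we have $B_j\to B^\rho$ in $H^2$. The functions $B_jf_j$ are inner. Along a subsequence, $f_j$ converges coefficientwise to $f\in\ZZ[[z]]$ with $f(0)\ne0$ and $|B^\rho f|\le1$ in the disc. By Cantor's theorem $f$ has no pole at $\lambda$. Hence $|f|\le1$, and $f$ is the constant $\pm1$.

Thus $B_jf_j\to\pm B^\rho$ weakly, and also in $H^2$ because all norms equal one. So $\|B_j(f_j\mp1)\|_2\to0$. But $f_j\mp1$ is a nonzero integer series, and the first nonzero coefficient of $B_j(f_j\mp1)$ has modulus at least $B_j(0)\to\lambda^\rho$. This is a contradiction.
\end{proof}

\section{Rests and their two ends}\label{sec:rests}

Fix an orbit $u_k=(\alpha+\alpha'k)\beta^k$ of order $r\in\{1,2\}$. Let $a_k$ be a nearest integer to $u_k$, and put
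\[
 Y_k=u_k-a_k,\qquad F(I)=\sum_{k\in I}Y_k^2.
\]
Fix also a horizon $N$. For $1\le n\le N$, let $X(n)$ be the largest $X\le N$ such that $\sum_{k\ge0}a_kz^k$ agrees modulo $z^X$ with a function of rank at most $n$. Then $X(n)$ is nondecreasing, and the function is unique when $X\ge2n$.

\begin{definition}
An index $n$ is a \emph{rest} if $K=X(n)/n$ satisfies $K\ge K_1$ and $F[n,X(n))\le K^{1/3}$.
\end{definition}

Here $K_1$ is a sufficiently large constant depending on $\lambda$. The constants in this section do not depend on $K_1$.

For a rest $n$, write $X=X(n)$ and $\eps=(\log K)/K$. Let $Q$ be the reduced denominator of the corresponding function, primitive with $Q(0)>0$, and let $d=\deg Q\le n$. We have $d\ge1$ because $a_k$ is not identically zero near $X$. Let $a'$ be the bilateral solution of $Q*a'=0$ that agrees with $a$ on $[n,X)$. Put $M=\lfloor X/10\rfloor$ and $\phi=\phi_M$. Finally, put $\rho=1$ if $|\alpha'|\le\beta^{-X/3}$, and $\rho=2$ otherwise.

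\begin{lemma}\label{lem:structure}
For a rest, $\|\phi\|_2\le\beta^\rho(1+C\eps)$, $Q(0)=1$ and $Q^*=\pm Q$. In particular $a'$ is integer-valued. The polynomial $Q$ has exactly $\rho$ zeros $\lambda_j$ in $|z|\le\lambda^{1/2}$, and
\begin{equation}\label{eq:degree}
 |\lambda_j-\lambda|\le\beta^{-X/10},\qquad n\ge\deg\lambda_j\ge K/\log^CK.
\end{equation}
With $p_+=\prod_j(1-z/\lambda_j)$ and $p_-=\prod_j(1-\lambda_jz)$, there is a real polynomial $\chi$ of degree at most $M$ such that
\begin{equation}\label{eq:chi}
 p_-\phi=(1+\chi)p_+,\qquad\chi(0)=0,\qquad\|\chi\|_2^2\le C\eps.
\end{equation}
\end{lemma}
\begin{proof}
The matrix $(a_{i+j})$ with $n\le i<n+d$ and $0\le j\le M$ has rank $d$, because $Q$ is minimal. Its indices are below $X/5$, where $\alpha'k\beta^k$ is exponentially small if $\rho=1$. Lemmas~\ref{lem:volume} and~\ref{lem:multiple} give
\[
 \|\phi\|_2^{M+1-d}\le(CX^2\beta^{2n+M})^\rho K^{d/2},
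\]
which proves the bound for $\|\phi\|_2$.

For $k=X-1,X-2$ we have $(\phi*a)_k=0$, and so
\[
 \beta^k\bigl((\alpha+\alpha'k)\phi(\lambda)-\alpha'\lambda\phi'(\lambda)\bigr)=(\phi*Y)_k=O(\sqrt X).
\]
Hence $\alpha'\phi(\lambda)$ and $\alpha\phi(\lambda)-\alpha'\lambda\phi'(\lambda)$ are $O(X^2\beta^{-X})$. Since $1/3\le|\alpha|\le C$ and $\phi'(\lambda)=O(1)$, the Taylor polynomial of $\phi$ at $\lambda$ of degree $\rho-1$ is $O(\beta^{-X/4})$ in both cases. Subtract it from $\phi$ and write the remainder as $B^\rho\psi$. As $K\to\infty$,
\[
 \psi(0)=\beta^\rho Q(0)+o(1),\qquad\|\psi\|_2\le\beta^\rho+o(1).
\]
Therefore $Q(0)=1$, and $\psi$ is close to the constant $\beta^\rho$ in $H^2$. By Rouch\'e's theorem, $\phi$ has exactly $\rho$ zeros in $|z|\le\lambda^{1/2}$, all within $\beta^{-X/10}$ of $\lambda$. They are zeros of $Q$.

Next, $\mathrm M(Q)\le\|\phi\|_2$, so Lemma~\ref{lem:reciprocal} applies. Condition (D) gives $n\ge\deg\lambda_j\ge X^{1/2}/\log^CX$. As $X=Kn$, this forces $X\ge K^2/\log^CK$, and \eqref{eq:degree} follows. Finally, $|p_-/p_+|=\prod_j|\lambda_j|$ on the circle. Thus $\|p_-\phi/p_+\|_2\le1+C\eps$, which gives \eqref{eq:chi}.
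\end{proof}

For a rational function $\sigma$ regular at $0$, put
\[
 T(\sigma)=\int\log(1+|\sigma|)+\sum_z\log\frac1{|z|},
\]
where $z$ runs over the poles in the open disc, with multiplicity. This quantity is subadditive.

\begin{lemma}\label{lem:continuation}
For a rest, let $0\le s\le n$ be such that $a=a'$ on $[s,X)$, and let $W\ge2+F[s,X)$. Let $\Pi$ be a real polynomial of degree at most $10$, with coefficients $O(1)$, divisible by $(1-\beta z)^rp_+p_-$. Put $v=\Pi*a'$.
\begin{enumerate}
\item[(a)] If $k$ is within distance $1/\eps$ of $[s,X)$, then $v_k^2\le C\eps W$.
\item[(b)] If $t=X$ or $t=s+10$, then $G_t=\sum_{k\ge0}v_{t+k}z^k$ satisfies $T(G_t)\le C(\eps W)^{1/4}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:chi}, $(1+\chi)\Pi$ is a multiple of $Q$. The same holds with $\Pi^*$ in place of $\Pi$, and $Q^*=\pm Q$. Hence
\begin{equation}\label{eq:twosided}
 v_k=-\sum_{j=1}^M\chi_jv_{k-j}=-\sum_{j=1}^M\chi_jv_{k+j}\qquad(k\in\ZZ).
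\end{equation}
On $[s+10,X)$ we have $v=-\Pi*Y$, so the sum of $v_k^2$ there is at most $CW$. Every index of this interval has $M$ further indices of it on one side, and Cauchy--Schwarz proves (a) inside it. Extending the interval by one index multiplies the sum of squares by at most $1+C\eps$. This proves (a).

Let $P=\mathsf P_+\bigl(\chi\sum_{-M\le k<0}v_{X+k}z^k\bigr)$. Then $G_X=-P/(1+\chi)$. By Jensen's formula, the sum of $\log(1/|z|)$ over the zeros of $1+\chi$ in the disc equals $\int\log|1+\chi|$, which lies in $[0,\|\chi\|_2]$. Also
\[
 \int\log(1+|G_X|)\le\int\log(1+|\chi|+|P|)\le\|\chi\|_2+\int|P|^{1/2}.
\]
Now \eqref{eq:kolmogorov} gives (b) for $t=X$. For $t=s+10$, the poles of $G_t$ are again zeros of $1+\chi$. The expansion of $G_t$ at infinity is $-\sum_{k<0}v_{t+k}z^k$, so the same estimate for the reversed sequence bounds $\int\log(1+|G_t|)$.
\end{proof}

The next lemma finds a new orbit at each end of a rest. Part (b) is the source of the doubling.

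\begin{lemma}\label{lem:ends}
Consider a rest.
\begin{enumerate}
\item[(a)] If $X<N$, there is an orbit $w$ of order $2r$ with
\[
 \sum_{0\le k<K^{1/2}}\bigl|w_k-(u-a')_{X+k}\bigr|^2\le1.
\]
Hence $F[X,X+\ell)\ge\frac12E_{2r}(\ell)-1$ for $\ell\le K^{1/2}$.
\item[(b)] Suppose that $1\le s\le n$, that $a=a'$ on $[s,X)$, and that $a_{s-1}\ne a'_{s-1}$. If $\ell$ is an integer, $W\ge2+F[s-\ell,X)$ and $K^{1/2}\le\ell\le K/(W\log K)^8$, then
\[
 F[s-\ell,s)\ge E_r(\ell)-(\log K)^{-2}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Put $Y'=u-a'$. Then $Y'\equiv Y\pmod1$, with $|Y'_k|\le1/2$ where $a_k=a'_k$ and $|Y'_k|\ge1/2$ elsewhere. In case (a), take $\ell=\lceil K^{1/2}\rceil$, $W=2+K^{1/3}$ and $J=[X-\ell,X+\ell)$. In case (b), take $J=[s-\ell,s+\ell)$. Let $\eta=(\eps W\ell)^{1/2}$, which is small and exceeds $K^{-1/2}$.

By Lemma~\ref{lem:continuation}(a), the sequence $(1-\beta z)^rp_+p_-*Y'$ has norm $O(\eta)$ in $\ell^2(J)$. Since $Y'$ is bounded on one half of $J$, this gives $|Y'_k|\le C^\ell$ on and near $J$. We have $\ell\le X/\log^8K$, so by \eqref{eq:degree} we may replace each $\lambda_j$ by $\lambda$. The resulting polynomial $(1-\beta z)^{r+\rho}(1-\lambda z)^\rho$ acts invertibly on $\ell^2(\ZZ)$. Therefore $Y'$ is within $C\eta$, in $\ell^2(J)$, of a sum $w^++w^-$ with $w^+\in\cU_{r+\rho}$ and $(w^-_{-k})_k\in\cU_\rho$.

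In case (a), $w^++w^-$ is bounded near the left end of $J$, and so is each summand. Thus $w^-$ has norm $O(\beta^{-\ell/3})=O(\eta)$ to the right of $X-\ell/2$. It follows that $|w^+_X|\ge1/3$ and that $|w^+_k|\le2/3$ on $[X-\ell/2,X)$. Further to the left $w^+$ is exponentially small. So $w_k=w^+_{X+k}$ is the required orbit, and the last assertion follows from $\|w_k\|\le|Y_{X+k}|+|w_k-Y'_{X+k}|$.

In case (b), the symmetric argument shows that $w_k=w^-_{s-1-k}$ is an orbit of order $\rho\le r$, and that
\[
 \sqrt{E_r(\ell)}\le\sqrt{F[s-\ell,s)}+C\eta.
\]
Square this inequality and use $\eta^2\le(W\log K)^{-7}$.
\end{proof}

We now divide $[0,N)$ into blocks. Put $x_0=0$. As long as there is a rest $n\ge x_{i-1}$, let $n_i$ be the least one and put $x_i=X(n_i)$. Let $I$ be the number of rests so chosen. For $1\le i\le I$, write $K^{(i)}$, $Q^{(i)}$, $a^{(i)}$ and $p_\pm^{(i)}$ for the objects $K$, $Q$, $a'$ and $p_\pm$ attached to $n_i$, and put
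\[
 F_i=F[x_{i-1},x_i),\qquad g_i=\log K^{(i)}.
\]
Let $s_i\le n_i$ be the least integer $s\ge x_{i-1}$ such that $a=a^{(i)}$ on $[s,x_i)$. The next lemma keeps the beginning of one recurrence away from the end of the previous one.

\begin{lemma}\label{lem:separation}
If $W=2+F_i\le(K^{(i)})^{1/3}$, then $s_i-x_{i-1}+10\ge K^{(i)}/(Wg_i^C)$.
\end{lemma}
\begin{proof}
Put $x=x_{i-1}$, $\Delta=s_i-x+10$, $a^{(0)}=0$ and $p^{(0)}_\pm=1$. Let $\hat a$ equal $a$ before $x_i$ and $a^{(i)}$ from $s_i$ on. Define
\[
 b(z)=\sum_{k\ge0}(\hat a-a^{(i-1)})_{x+k}z^k\in\ZZ[[z]],\qquad
 \Pi=(1-\beta z)^rp_+^{(i)}p_-^{(i)}p_+^{(i-1)}p_-^{(i-1)}.
\]
The sequence $\Pi*\hat a$ equals $-\Pi*Y$ before $x+\Delta$ and $\Pi*a^{(i)}$ afterwards. Fix a small $\delta>0$. If $K_1$ is large, Lemma~\ref{lem:continuation}(b), applied to both rests, gives
\[
 \Pi b=y+\sigma,\qquad T(\sigma)\le\delta^2.
\]
Here $y$ is a polynomial of degree less than $\Delta$, with coefficients $O(1)$ and $\|y\|_2^2\le CW$. For $i=1$, the bounded discrepancy in the first ten coefficients is included in $y$.

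Let $\sigma_0$ be the Blaschke product of the poles of $\sigma$ in the disc, multiplied by the outer function of modulus $(1+|\sigma|/\delta)^{-1}$. Put $\sigma_1=\sigma_0\sigma$. Then
\[
 |\sigma_0|\le1,\qquad|\sigma_1|\le\delta,\qquad\sigma_0(0)\ge e^{-\delta}.
\]
By the Schwarz lemma $\sigma$, and hence $\Pi b$, is $O(1)$ on $|z|\le\lambda^{1/2}$. In particular $|b_k|\le C^{k+1}$, with $C$ independent of $\delta$.

Write $\mathsf H(f)$ and $\mathsf T(f)$ for the $m\times m$ Hankel and lower triangular Toeplitz matrices of a series $f$. The entries of $\mathsf T(\sigma_0)\mathsf H(\sigma)\mathsf T(\sigma_0)^{\mathsf T}$ are the coefficients of
\[
 \sigma_0(w)\frac{z\sigma_1(z)-w\sigma_1(w)}{z-w}-w\sigma_1(w)\frac{\sigma_0(z)-\sigma_0(w)}{z-w}.
\]
Each term is a Hankel matrix times a Toeplitz matrix, so the operator norm is at most $2\delta$. Also $\|\mathsf H(y)\|_{\rm HS}^2\le CW\Delta$. Finally, $\mathsf H(b)\mathsf T(\Pi)^{\mathsf T}$ differs from $\mathsf H(\Pi b)$ only in its first ten columns. For $m\ge CW\Delta/\delta^2$, apply Lemma~\ref{lem:volume} to $\mathsf T(\sigma_0)\mathsf H(b)\mathsf T(\Pi)^{\mathsf T}\mathsf T(\sigma_0)^{\mathsf T}$. It gives $|\det\mathsf H(b)|\le C^m\delta^{m-10}$, which is less than one for a suitable fixed $\delta$. These determinants are integers, so $b$ has rank at most $CW\Delta$.

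The function $b$ has a pole in $|z|\le\lambda^{1/2}$. Otherwise Cauchy's estimate gives $|b_k|\le C\beta^{k/2}$. But $b_k=w_k+O(1)$ for $k<K_1^{1/2}$, where $w$ is the orbit of Lemma~\ref{lem:ends}(a), or $w=u$ if $i=1$. Every orbit of order at most four satisfies $\max_{0\le j<4}|w_{k+j}|\ge c(1+k)^{-3}\beta^k$, so this is impossible for large $K_1$.

Up to a polynomial, $b$ is the difference of two functions with reduced denominators $Q^{(i)}$ and $Q^{(i-1)}$, the second being absent if $i=1$. Suppose that no zero of $p_+^{(i)}$ is a pole of $b$. Then $p_+^{(i)}$ divides $p_+^{(i-1)}$. Since $\rho$ is nondecreasing in $X$, the two are equal, and $b$ has no pole in $|z|\le\lambda^{1/2}$. This has been excluded. Hence a zero of $p_+^{(i)}$ has degree at most $CW\Delta$, and \eqref{eq:degree} completes the proof.
\end{proof}

For the explicit constant we need one more estimate, which applies also to recurrences that are not rests.

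\begin{lemma}\label{lem:exit}
Let $r=1$. For all $A,\delta>0$ there is $L$, independent of the orbit, with the following property. Let $Q$ and $\phi=\phi_M$ be as in Lemma~\ref{lem:multiple}, with $\|\phi\|_2\le\beta\mu$ and $1\le\mu\le3/2$. Suppose that $a$ agrees with a solution $a'$ of $Q*a'=0$ on $[X-M-1,X)$ but not at $X$. If $X\ge L$ and $F[X-M-1,X+L)\le A$, then
\[
 |Y_X|+\sqrt{(\mu^2-1)F[X-M,X)}\ge1-\delta.
\]
\end{lemma}
\begin{proof}
Consider a sequence of counterexamples with $L\to\infty$. Since $(\phi*a)_{X-1}=0$, the number $\kappa=u_X\phi(\lambda)$ is bounded, and $\phi(\lambda)\to0$. The polynomial $\psi=(\phi-\phi(\lambda))/B$ has degree at most $M$ and satisfies $\psi(0)=\beta Q(0)+o(1)$ and $\|\psi\|_2\le\beta\mu+o(1)$. So eventually $Q(0)=1$, and $b=\sum_{k\ge0}(a-a')_{X+k}z^k$ has integer coefficients. With $y=\sum_{-M\le k<L}Y_{X+k}z^k$ and $g=\mathsf P_+(\phi y)$, we have
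\[
 \phi b=\frac\kappa{1-\beta z}-g+O(z^L).
\]
By \eqref{eq:kolmogorov}, $g$ is bounded in $H^{1/2}$. Pass to a subsequence along which $\kappa,\phi,g$ and the coefficients of $b$ converge. By Cantor's theorem $b_\infty$ has no pole at $\lambda$. As $\phi_\infty(\lambda)=0$, it follows that $\kappa_\infty=0$ and $g_\infty(\lambda)=0$, and that $|g_\infty(0)|=|b_\infty(0)|\ge1$. Since $B=\beta-(\beta-\lambda)/(1-\lambda z)$,
\[
 \sum_{j=0}^M\psi_jY_{X-j}=\int\overline B\phi y+o(1)=\beta g(0)-(\beta-\lambda)g(\lambda)+o(1).
\]
The right side has modulus at least $\beta-o(1)$. Applying Cauchy--Schwarz to the terms with $j\ge1$ gives a contradiction.
\end{proof}

We now fix $K_1$ so large that all the preceding statements hold and, in addition,
\begin{equation}\label{eq:basic}
 \log n_i\ge0.9\,g_i,\qquad F_i\ge1\qquad(1\le i\le I).
\end{equation}
This is possible by \eqref{eq:degree}, Lemma~\ref{lem:ends}(a), and the divergence of $E_4$. For a rest with $r=1$ we may take $\mu=1+C\eps$ in Lemma~\ref{lem:exit}, and the left side of its conclusion is then at most $3/4$ if $K_1$ is large. Since $x_i\ge2^i$, we obtain
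\begin{equation}\label{eq:expensive}
 g_i+F_{i+1}\longrightarrow\infty\quad\text{as }i\to\infty\qquad(r=1,\ i<I),
\end{equation}
uniformly in the orbit and the horizon.

\section{Doubling and the logarithmic bound}\label{sec:doubling}

From now on constants may depend on $K_1$. We first treat ranges without rests.

\begin{lemma}\label{lem:norests}
There is $\gamma>0$ with the following property. If $1\le x\le y\le N$, if $[x,y)$ contains no rest, and if $W\ge2+F[x,X(y))$, then
\[
 F[x,y)\ge\gamma\log(y/x)-C\log W.
\]
For $r=1$ and $\lambda\ge7/9$, one may take $\gamma=0.203$.
\end{lemma}
\begin{proof}
Normal indices will refer to $(a_{x+k})_{k\ge0}$. For a function $f$ on $(0,\infty)$, put
\[
 \langle f\rangle_n=\sum_{k\ge0}f\Bigl(\frac{k+1}n\Bigr)Y_{x+k}^2.
\]
Let $w(t)=\max\{0,\min(t,2-t)\}$, so that $\sum_{0\le i,j<n}Y_{x+i+j}^2=n\langle w\rangle_n$. Fix $0<h<\lambda^{4r}$. If $\langle w\rangle_n<h$, Lemma~\ref{lem:volume} bounds the $n$th Hankel determinant by $(Cn^2\beta^{x+2n})^rh^{n/2}$ for $n\ge x$. Thus, for a large constant $C_2$,
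\begin{equation}\label{eq:hankel}
 \langle w\rangle_n\ge h\qquad\text{for every normal }n\ge C_2x.
\end{equation}

Put $R=\max(K_1,W^3)$. As there is no rest, $X(k)\le Rk$ for $k\in[x,y)$. If $n<m$ are consecutive normal indices and $R(x+n)<y$, Kronecker's description gives
\begin{equation}\label{eq:reach}
 x+n+m-1\le X(x+n)\le R(x+n).
\end{equation}
The first inequality is an equality if $m>x+n$, by uniqueness. For the same reason, no such $n$ is the last normal index. Hence the consecutive pairs with $C_2x\le n\le y/(8R)$ cover the range $[2C_2Rx,y/(8R)]$, and they satisfy $x+2m\le y$.

For such a pair write $K=m/n$, and define
\[
 \omega(t)=\min(t,1)\mathbf 1_{\{t\le2\}},\qquad\Theta_K(t)=\int_1^K\omega(t/s)\,\frac{ds}s.
\]
The sum of $\Theta_K(t/n)$ over all pairs is at most $\int_0^\infty\omega(s)\,ds/s=1+\log2$. It is therefore enough to prove, for each pair, that
\begin{equation}\label{eq:pair}
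 \langle\Theta_K\rangle_n\ge(1+\log2)\,\gamma\log K.
\end{equation}
Suppose that $K\ge K_2$, a large constant. Since $x+n$ is not a rest, \eqref{eq:reach} gives $F[x+n,x+n+m)\ge(K/2)^{1/3}$. As $\Theta_K\ge1/4$ on $[1,K+1]$, we get $\langle\Theta_K\rangle_n\ge\log K$. For $K<K_2$, use \eqref{eq:hankel} and $\Theta_K\ge(1-1/K)w$. This proves \eqref{eq:pair} for some $\gamma>0$. The value $0.203$ for $K<K_2$ is obtained in Appendix~\ref{app:constant}.
\end{proof}

Complete the block notation by putting $x_{I+1}=n_{I+1}=N$, $g_{I+1}=0$ and $F_{I+1}=F[x_I,N)$. For $1\le i\le I+1$, set
\[
 x_{i-1}^*=\max(x_{i-1},1),\qquad t_i=\log(n_i/x^*_{i-1}),\qquad\Lambda_i=\log(2+F_i+g_i).
\]
Then $\sum_i(t_i+g_i)=\log N$ and $\sum_iF_i=F[0,N)$. Lemma~\ref{lem:norests} gives
\begin{align}
 F_{I+1}&\ge\gamma t_{I+1}-C\Lambda_{I+1},\label{eq:last}\\
 F_i&\ge\gamma t_i-C\Lambda_i+F[x_{i-1},2x_{i-1})\qquad(i\le I).\label{eq:exitonly}
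\end{align}

\begin{proposition}\label{prop:block}
For $i\le I$ there is an integer $0\le\ell_i<N$ with $\log(1+\ell_i)\ge g_i-C\Lambda_i$ such that, for every $0\le\ell\le\min(\ell_i,x_{i-1})$,
\[
 F_i\ge E_r(\ell_i)-g_i^{-2}+(\gamma t_i-C\Lambda_i)_++F[x_{i-1},x_{i-1}+\ell).
\]
\end{proposition}
\begin{proof}
Put $W=2+F_i$ and $K=K^{(i)}$, and let $C_0\ge8$ be large. If $(Wg_i)^{C_0}>K^{1/3}$, then $g_i\le C\Lambda_i$. In this case take $\ell_i=0$ and use Lemma~\ref{lem:norests}.

Otherwise take $\ell_i=\lfloor K/(Wg_i)^{C_0}\rfloor$. Lemma~\ref{lem:separation} gives $s_i-x_{i-1}\ge2\ell_i$. In particular $a$ and $a^{(i)}$ differ at $s_i-1$, and the intervals
\[
 [x_{i-1},x_{i-1}+\ell),\qquad[2x^*_{i-1},\lfloor s_i/2\rfloor),\qquad[s_i-\ell_i,s_i),\qquad[s_i,n_i)
\]
are disjoint. Apply Lemma~\ref{lem:ends}(b) to the third, and Lemma~\ref{lem:norests} to the second and fourth when they are nonempty.
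\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:log}]
First take $r=2$, and put $\vartheta(t)=t+\sqrt t$. We prove by induction on $N$ that
\begin{equation}\label{eq:induction}
 E_2(N)\ge c_0\bigl(\vartheta(\log N)-C_1\bigr)
\end{equation}
for a suitable $C_1$ and a small $c_0>0$. By \eqref{eq:basic}, the increment of $\vartheta(\log x)$ across the $i$th block is at most
\[
 \Delta_i=2t_i+1+g_i+\tfrac12\sqrt{g_i}.
\]
By \eqref{eq:last}, $F_{I+1}\ge\max(0,ct_{I+1}-C)$. We can therefore fix $C_1$ so that $F_{I+1}\ge c_0(\Delta_{I+1}-C_1)$ for all small $c_0$. It remains to prove $F_i\ge c_0\Delta_i$ for $i\le I$.

Suppose that this fails. Since $F_i\ge1$, we have $t_i+g_i\ge1/(3c_0)$, and also $\Lambda_i\le C\log(t_i+g_i)$. The induction hypothesis gives $E_2(\ell_i)\ge c_0(g_i+\sqrt{g_i}-C\Lambda_i)$. Proposition~\ref{prop:block} then implies
\[
 \tfrac12c_0\sqrt{g_i}+(\gamma t_i-C\Lambda_i)_+<c_0(2t_i+C\Lambda_i)+g_i^{-2},
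\]
with $C$ independent of $c_0$. This is false for small $c_0$. If $t_i\ge g_i^{1/3}$, then $t_i$ is large and the second term on the left exceeds the right side. If $t_i<g_i^{1/3}$, then $g_i\ge1/(6c_0)$ and the first term does. This proves \eqref{eq:induction}, and the first assertion follows because $E_1\ge E_2$.

Now take $r=1$ and $\lambda\ge7/9$. Suppose that $\gamma_1=\liminf E_1(N)/\log N$ is less than $0.203$, and consider minimizing orbits along a sequence of horizons realizing the lower limit. Then $\sum_i(F_i+g_i)=O(\log N)$, so \eqref{eq:expensive} gives $I=o(\log N)$. By concavity, $\sum_i\Lambda_i=o(\log N)$.

Bound the last terms of Proposition~\ref{prop:block} and of \eqref{eq:exitonly} from below by Lemma~\ref{lem:ends}(a) and \eqref{eq:induction}. For $2\le i\le I$ we obtain
\[
 F_i\ge0.203\,t_i+\max\bigl\{\gamma_1g_i+c\min(g_{i-1},g_i),\ cg_{i-1}\bigr\},
\]
up to errors whose sum over $i$ is $o(\log N)$. The maximum is at least $\gamma_1g_i+c'g_{i-1}$, as one sees by comparing $g_i$ with $cg_{i-1}/2$. For $i=1$ and $i=I+1$ we have $F_i\ge0.203\,t_i+\gamma_1g_i-o(\log N)$. Summation gives
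\[
 E_1(N)\ge\gamma_1\log N+c''(\log N-g_I)-o(\log N)
\]
for some $c''>0$, where $g_I=0$ if $I=0$. By \eqref{eq:basic}, $g_I\le0.6\log N$. This contradicts the choice of the horizons.
\end{proof}

\section{Gaussian digits and a subexponential bound}\label{sec:gauss}

For the rest of the paper, $\lambda\ge7/9$. This section uses only the transcendence of $\lambda$.

\begin{proposition}\label{prop:pressure}
As $L\to\infty$, uniformly in real $x_0,c_1,\ldots,c_L$,
\[
 \int_{x_0}^{x_0+1}\exp\Bigl(-6\sum_{k=1}^L\|x\beta^k-c_k\|^2\Bigr)dx\le\beta^{-L+o(L)}.
\]
\end{proposition}
\begin{proof}
Let $U_k$ be independent integers with $\PP(U_k=j)$ proportional to $e^{-\pi^2j^2/6}$. By Poisson summation,
\[
 \theta(y)=\EE e^{2\pi iU_ky}=\frac{\sum_ae^{-6(y-a)^2}}{\sum_ae^{-6a^2}}\ge e^{-6\|y\|^2},
\]
and $p_0=\PP(U_k=0)<\sqrt{\pi/6}<\lambda$. For a finite set $J\subset\ZZ$, put $S_J=\sum_{k\in J}U_k\beta^k$ and
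\begin{equation}\label{eq:G}
 G_J(u)=\EE e^{-uS_J^2}=\sqrt{\pi/u}\int_\RR e^{-\pi^2x^2/u}\prod_{k\in J}\theta(x\beta^k)\,dx.
\end{equation}
Bound the integrand of the proposition by $Ce^{-\pi^2(x-x_0)^2}\prod_k\theta(x\beta^k-c_k)$ and expand in characters. This bounds the integral by $CG_{[1,L]}(1)$.

Let $\EE_u$ denote expectation with the normalized weight $e^{-uS_J^2}$, and put
\[
 m_J(u)=u\,\EE_uS_J^2=-u(\log G_J)'(u).
\]
Then $m_{J+1}(u)=m_J(\beta^2u)$. Also $m_J\le1/2$, because $\sqrt u\,G_J(u)$ increases by \eqref{eq:G}.

We use the following monotonicity from \cite{RSD}. For a centered Gaussian law on $\ZZ^J$ and linear forms $f,f'$, one has $\operatorname{Cov}(f^2,f'^2)\ge0$. Indeed, for independent samples $x,x'$, twice the covariance is $\EE[(ff')(x+x')\,(ff')(x-x')]$, and $x\pm x'$ are independent and identically distributed given their common class modulo $2$. Consequently, inserting a weight $e^{-tf'^2}$ with $0\le t\le\infty$ cannot increase $\EE f^2$. In particular, $m_J$ increases with $J$.

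Fix an integer $b\ge0$, let $n$ be large, and take $J=[0,n)$. Write $m=m_J$ and $m_4(u)=u^2\EE_uS_J^4$. By \eqref{eq:G}, $G_J(\beta^{2b})\ge c\beta^{-n-b}$. By transcendence, $G_J(u)\to p_0^n$ as $u\to\infty$. Thus $\int_{\beta^{2b}}^\infty m\,du/u\ge cn$, with $c$ independent of $b$. The identity $um'=m+m^2-m_4$ shows that the corresponding integral of $m_4$ is at most twice that of $m$. Substitute $u=\beta^{2(s+jn)}$ in the integral of $m-m_4/4$. We find $s\in[b,b+n)$ and $j_0<\infty$ with
\[
 \sum_{0\le j<j_0}\bigl(m-\tfrac14m_4\bigr)\bigl(\beta^{2(s+jn)}\bigr)\ge c.
\]
Consider the disjoint blocks $J_j=J+\lfloor s\rfloor+jn$, and weight the law of each $S_{J_j}$ by $\exp(-\beta^{2(s-\lfloor s\rfloor)}S_{J_j}^2)$. The resulting independent symmetric variables have total variance at least $c$, and their fourth moments sum to at most $C$ times this variance.

Repeat the construction with $b$ beyond all the blocks already used. We obtain families of disjoint weighted blocks whose total variance $\sigma^2$ is arbitrarily large and whose fourth moments sum to at most $C\sigma^2$. By Lyapunov's theorem, their sum divided by $\sigma$ converges in law to a standard Gaussian. Let $J_*$ be the union of the blocks. Monotonicity allows us to insert the weights, and gives
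\[
 m_{J_*}(t/\sigma^2)\ge\frac t{1+2t}-o(1),
\]
locally uniformly in $t>0$. Hence, for every $\delta>0$, there are a finite $J_*$ and $u_0>0$ with $m_{J_*}\ge1/2-\delta$ on $[u_0,\beta^2u_0]$. All but $O_\delta(1)$ of the translates $J_*+j$, $1\le j\le L$, lie in $[1,L]$. Therefore
\[
 -\log G_{[1,L]}(1)=\int_0^1m_{[1,L]}(u)\,\frac{du}u\ge(L-O_\delta(1))(1-2\delta)\log\beta.\qedhere
\]
\end{proof}

\section{Entropy, action, and the proof of the main theorem}\label{sec:entropy}

Let $\xi$ be a bounded real random variable. For $k\le0$, let $a_k=\lfloor\xi\beta^k+1/2\rfloor$ and $Y_k=\xi\beta^k-a_k$, and let $\cF_k$ be generated by $(a_j)_{j\le k}$. Let $H_k$ be the entropy of the conditional law of $a_k$ given $\cF_{k-1}$. This is a random variable, and the conditional law has at most three atoms. Put
\[
 H=\sum_{k\le0}\EE H_k,\qquad\cA=\sum_{k\le0}\EE V(Y_k),\qquad\Sigma_L=\sum_{k\le0}\EE\Var(Y_k\mid\cF_{k-L}).
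\]
Assume $\cA<\infty$, and put $S=1+H+\cA$. No parameter or constant in the next two propositions depends on the law of $\xi$.

\subsection{Steps of substantial entropy}

\begin{proposition}\label{prop:dense}
For all $\eps,\delta>0$ there are $L$ and $C'$ such that
\[
 \sum_{k\le0}\EE[H_k;\,H_k\ge\delta]\le6\Sigma_L+\eps S+C'.
\]
\end{proposition}
\begin{proof}
We shall choose $\kappa$ small, then $\rho$ small, then $L$ large. Take $n$ large in terms of these and of the law of $\xi$, and put $J=\lfloor\rho n/S\rfloor$. Let $\xi_1,\ldots,\xi_J$ be independent copies of $\xi$. Let $\tau_1,\ldots,\tau_J$ be independent of them and of each other, and uniform on the $n$ integers ending at $-L$. Put
\[
 x=\sum_i\xi_i\beta^{\tau_i},\qquad\tilde x=\bigl(\lfloor x\rfloor,\lfloor x\beta^L/\kappa\rfloor\bigr).
\]
For $0\le j\le L$, let $\cG_j$ be generated by all the $\tau_i$ and by the integers $a^{(i)}_k$, $k\le\tau_i+j$, of all the copies. The copies are conditionally independent given $\cG_j$. We estimate the entropy $H(\tilde x\mid\cG_0)$ in two ways.

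We have $\EE\Var(x\mid\cG_0)\le\rho$, so $H(\lfloor x\rfloor\mid\cG_0)\le C$. Modulo one, $x\beta^j$ equals $\sum_iY^{(i)}_{\tau_i+j}$. If $c_j$ is the conditional mean of this sum given $\cG_0$, then $\EE\|x\beta^j-c_j\|^2\le(J/n)\Sigma_L$. The function $\Phi(x)=6\sum_{j=1}^L\|x\beta^j-c_j\|^2$ varies by $O(1)$ on each cell of $\tilde x$. By Proposition~\ref{prop:pressure}, the sum of $e^{-\Phi}$ over the cells in a unit interval is at most $e^{o(L)}/\kappa$. Gibbs' inequality now gives
\begin{equation}\label{eq:upper}
 H(\tilde x\mid\cG_0)\le6L(J/n)\Sigma_L+o(L).
\end{equation}

On the other hand, the chain rule and conditional independence give
\begin{equation}\label{eq:chain}
 H(\tilde x\mid\cG_0)\ge\sum_{j=1}^L\sum_{i=1}^JI\bigl(\tilde x;a^{(i)}_{\tau_i+j}\mid\cG_{j-1}\bigr),
\end{equation}
where $I$ is mutual information. Given $\tilde x$ and $\cG_{j-1}$, estimate $\xi_i\beta^{\tau_i+j}$ by subtracting from $x\beta^j$ the conditional means of the other summands. Up to a rounding error of size $\kappa$, the error depends only on the other copies, and its mean square is at most $\beta^2(J/n)\sum_k\EE Y_k^2\le\rho$. So we recover $a^{(i)}_{\tau_i+j}$ unless $|Y^{(i)}_{\tau_i+j}|\ge1/2-2\kappa$, or an event of probability at most $\rho/\kappa^2$, independent of the $i$th copy, occurs.

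By Fano's inequality, a variable with three values that can be guessed with error probability $p$ has conditional entropy at most $\eps\delta/4+C_{\eps,\delta}\,p$. Apply this on the $\cG_{j-1}$-measurable event that the step has entropy at least $\delta$, and note that $\sum_k\PP(H_k\ge\delta)\le H/\delta$. The inner sum in \eqref{eq:chain} is then at least
\[
 \frac Jn\Bigl(\sum_{k\le-L}\EE[H_k;\,H_k\ge\delta]-\frac{\eps H}4-\frac{C_{\eps,\delta}\,\cA}{V(1/2-2\kappa)}-\frac{C_{\eps,\delta}\,\rho H}{\kappa^2\delta}\Bigr).
\]
Choose $\kappa$ and $\rho$ so that the three negative terms total at most $\eps S/2$. Compare with \eqref{eq:upper} and divide by $LJ/n\ge L\rho/(2S)$. For large $L$, the term $o(L)$ contributes at most $\eps S/2$. The indices $k>-L$ contribute at most $L\log3$.
\end{proof}

\subsection{Steps of small entropy}

Put $\alpha=1.001$. Since $0.203\,\pi^2>2.003$, we can fix $0<q<1$ with $0.203\,\pi^2q>2\alpha$. Let $d_{-1}=0$ and $d_i=\lceil\exp(q^{-i})\rceil$ for $i\ge0$. The action of an interval of indices is the sum of $V(Y_k)$ over it.

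\begin{lemma}\label{lem:list}
Fix $k$, a past $(a_j)_{j<k}$, and a level $i\ge0$. Consider the words $(a_k,\ldots,a_{k+t-1})$, $t\le d_i$, produced by real numbers $\xi$ that have this past and have action at most $\alpha\log d_i$ on $[k,k+t+d_{i-1})$. All these words are prefixes of a list of at most $C$ words.
\end{lemma}
\begin{proof}
We may assume that $i$ is large. For each maximal word choose a witness $\xi$, restrict its sequence $Y$ to $[k,k+t+d_{i-1})$, and extend by zero. These vectors have squared norm at most $R=\alpha\pi^{-2}\log d_i$.

Suppose that two maximal words, with witnesses $\xi,\xi'$, first differ at $j$. Then $|\xi-\xi'|\beta^{j-1}\le1$. The action bound keeps $|Y_j|$ at distance at least $1/(\pi d_i)$ from $1/2$, so $|\xi-\xi'|\beta^j\ge1/(\pi d_i)$. Hence the progression $(\xi-\xi')\beta^m$ is an orbit starting between $j-C$ and $j+C\log d_i$. By the proof of Theorem~\ref{thm:log}, the squared distance between the two vectors is at least
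\[
 E_1(d_{i-1}-C\log d_i)-C\ge(0.203\,q-o(1))\log d_i\ge(2+c)R.
\]
Distinct vectors therefore have inner product at most $-cR/2$. The squared norm of their sum is nonnegative, so there are at most $1+2/c$ of them.
\end{proof}

\begin{proposition}\label{prop:sparse}
For all $0<\eps<1/2$ and $L\ge1$ there are $\delta>0$ and $C'$ such that
\[
 \sum_{k\le0}\EE[H_k;\,H_k<\delta]\le\alpha^{-1/2}(\cA-\pi^2\Sigma_L)+C\eps S+C'.
\]
\end{proposition}
\begin{proof}
Put $m_0=1$. Given $m_j$, let $\ell_j\ge2$ be the least integer for which $[m_j-\ell_j,m_j)$ has action at least $\alpha\log\ell_j$. Call this interval a \emph{gap}, and put $m_{j+1}=m_j-\ell_j$. The number of gaps is at most twice the total action, so the process stops at some $m_*$. Every interval $[m_*-\ell,m_*)$ with $\ell\ge2$ has action less than $\alpha\log\ell$. By Theorem~\ref{thm:log}, $a_k=0$ for $k<m_*-C$.

We have $\int_0^\infty\EE\#\{j:\log\ell_j\ge t\}\,dt\le\cA$. For any large $t_0$ there is therefore $L_0$ with $t_0\le\log L_0\le t_0e^{1/\eps}$ and
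\begin{equation}\label{eq:fewlong}
 \log L_0\cdot\EE\#\{j:\ell_j\ge L_0\}\le\eps\cA.
\end{equation}
The number $t_0$ will depend only on $\eps$ and $L$. Call a gap \emph{long} if $\ell_j\ge L_0$. Let $\Gamma$ be the union of the long gaps, and $\cA_\Gamma$ its mean action.

Remove the first index of each long gap, and divide the remainder into \emph{segments}: the segment of level $i$ consists of the indices $k$ with $d_{i-1}<m_j-k\le d_i$. A gap has $O(\log\log\ell_j)$ segments. By the minimality of $\ell_j$, Lemma~\ref{lem:list} applies to each segment and to each of its terminal parts.

\smallskip\emph{Coding the long gaps.}
Let $\Omega$ record $m_*$, the positions of the long gaps, and, for every segment, a word of its list that it follows. A long gap and its list entries cost at most $\log\ell_j+C\log\log\ell_j\le\alpha^{1/2}\log\ell_j$ in entropy. The stretches outside the long gaps have mean total length at most $2L_0\cA$, and we code their lengths by a geometric law of parameter $\eps/L_0$. Using \eqref{eq:fewlong}, we get
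\[
 H(\Omega)\le\alpha^{-1/2}\cA_\Gamma+C\eps S+C'.
\]

Let $H'_k$ be the entropy of the conditional law of $a_k$ given $\cF_{k-1}$ and $\Omega$. The differences $H_k-\EE[H'_k\mid\cF_{k-1}]$ are nonnegative, and their means sum to at most $H(\Omega)$. Moreover, $H'_k=0$ outside a set of indices that is determined by $\Omega$ and has mean size at most $CL_0S$. Let $\hat a_k$ be the most likely value of $a_k$ given $\cF_{k-1}$. On the exceptional set, Fano's inequality gives
\[
 H'_k\le\eps/L_0+C'\,\PP(a_k\ne\hat a_k\mid\cF_{k-1},\Omega).
\]
On $\{H_k<\delta\}$, we have $\PP(a_k\ne\hat a_k\mid\cF_{k-1})=o(H_k)$ as $\delta\to0$. For small $\delta$, it follows that
\begin{equation}\label{eq:coded}
 \sum_k\EE[H_k;\,H_k<\delta]\le\alpha^{-1/2}\cA_\Gamma+C\eps S+C'.
\end{equation}

\smallskip\emph{The long gaps are predictable.}
Let $1-p_j$ be the conditional probability, given $\cF_{j-1}$, of the value that $a_j$ actually takes. Then $\sum_j\EE p_j\le H$. Put $Z_k=Y_k-\EE[Y_k\mid\cF_{k-L}]$. Resample $\xi$ given $\cF_{k-L}$. The new integers first differ from the old ones at $j$ with probability at most $p_j$, and then $Y_k$ changes by at most $\min(1,\beta^{k+1-j})$. Thus $|Z_k|\le\beta^k+\beta^L\sum_{j\le0}\beta^{-|j-k|}p_j$. By Cauchy--Schwarz,
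\begin{equation}\label{eq:Z}
 \sum_{k\in\Gamma}Z_k^2\le C_L\Bigl(1+\#\{\text{long gaps}\}+\sum_{j\text{ in a segment}}p_j^2\Bigr).
\end{equation}

Fix a small $\kappa>0$, and call $j$ \emph{surprising} if $p_j>\kappa$. The other indices contribute at most $\kappa H$ to the mean of the last sum. The mean number of surprising indices is at most $H/\kappa$, and whether $k$ is surprising is known at time $k$. Given $\cF_k$, the probability of following a word of the level-$i$ list at $k+1$ through $s$ further surprising indices is at most $C(1-\kappa)^s$. Apply this to the first surprising index of a segment. In the segments of levels $i>i_0$, the mean number of surprising indices in excess of $1+\sqrt{\log d_i}$ per segment is at most
\[
 C\kappa^{-2}H\sum_{i>i_0}(1-\kappa)^{\sqrt{\log d_i}}\le\kappa H,
\]
provided $i_0$ is large. In a gap of length $\ell$, at most $d_{i_0}+C\sqrt{\log\ell}$ surprising indices remain, and this is less than $\kappa\log\ell-1$ if $t_0$ is large. So the mean of \eqref{eq:Z} is at most $C_L(1+2\kappa S)$. Choose $\kappa$ with $2C_L\kappa\le\eps^2$.

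By orthogonality, $\sum_k\EE(Y_k-Z_k)^2=\sum_k\EE Y_k^2-\Sigma_L$. Also $Y_k^2\le(1+\eps)(Y_k-Z_k)^2+2\eps^{-1}Z_k^2$. Summing this over $\Gamma$ gives
\[
 \Sigma_L\le\EE\sum_{k\notin\Gamma}Y_k^2+C\eps S+C'\le\pi^{-2}(\cA-\cA_\Gamma)+C\eps S+C'.
\]
Together with \eqref{eq:coded}, this proves the proposition.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a small $\eps$ and put $\delta_1=1$. Given $\delta_j$, let $L_j$ be provided by Proposition~\ref{prop:dense}, and let $\delta_{j+1}<\delta_j$ be provided for $L_j$ by Proposition~\ref{prop:sparse}. For some $j\le\lceil1/\eps\rceil$, the steps with $\delta_{j+1}\le H_k<\delta_j$ contribute at most $\eps H$ to $H$. Add the two propositions for this $j$. Since $6<\alpha^{-1/2}\pi^2$, we obtain
\[
 H\le\alpha^{-1/2}\cA+C\eps(1+H+\cA)+C'.
\]
As $\alpha>1$, a sufficiently small $\eps$ gives $H\le\cA+C$ for every $\xi$.

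Now put $D_R=\int_0^R|\widehat\nu_\lambda(t/2)|^2\,dt$, and let $\xi$ have density $|\widehat\nu_\lambda(t/2)|^2/D_R$ on $[0,R]$. By \eqref{eq:fourier}, $\cA$ is finite and the differential entropy of $\xi$ equals $\cA+\log D_R$. This is at most the entropy of the nearest integer $a_0$, and hence at most $H$. Thus $D_R$ is bounded, and Plancherel's theorem gives an $L^2$ density.

If $\lambda$ satisfies (D), so does $\lambda^2$, because a square root of $\eta$ has degree at most $2\deg\eta$ and Mahler measure at most $\mathrm M(\eta)$. The measure $\nu_\lambda$ is the convolution of $\nu_{\lambda^2}$ with a dilate of $\nu_{\lambda^2}$. If $\lambda^2\ge7/9$, both factors lie in $L^2$, so their convolution is continuous.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
Write $\mathrm h(\eta)=(\log\mathrm M(\eta))/\deg\eta$. We use the following case of \cite[Theorem~1]{NW}, obtained by taking $E=e$ there. Fix a complex $\theta\ne0$ and $C_0\ge1$. If $\eta_1,\eta_2$ generate a number field of degree $D$, with $\mathrm h(\eta_1)\le C_0/D$ and $\mathrm h(\eta_2)\le C_0$, then
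\[
 |e^\theta-\eta_1|+|\theta-\eta_2|\ge\exp\bigl(-C(\theta,C_0)D^2\log^2(3D)\bigr).
\]
Let $\eta$ have degree $d$ and bounded Mahler measure. If it is close to $e^{-a}$, take $\theta=\eta_2=-a$ and $\eta_1=\eta$. If it is close to $a\pi^b$, take $\theta=i\pi$, $\eta_1=-1$ and $\eta_2=i(\eta/a)^{1/b}$. In both cases $D=O(d)$, and (D) follows. Finally, $\pi/4$, $e^{-1/4}$ and $9/\pi^2$ all exceed $7/9$.
\end{proof}

\appendix

\section{The explicit constant}\label{app:constant}

We complete the proof of Lemma~\ref{lem:norests}, keeping its notation. Let $r=1$ and $\lambda\ge7/9$. We may take $h=0.3659<(7/9)^4$ in \eqref{eq:hankel}, and we may enlarge $C_2$. Since $0.344>0.203(1+\log2)$, it suffices to prove
\begin{equation}\label{eq:target}
 \langle\Theta_K\rangle_n\ge0.344\log K\qquad(1<K<K_2).
\end{equation}

Direct integration gives
\[
 \Theta_K(t)=\begin{cases}
 (1-1/K)t,&0<t\le1,\\
 1+\log\min(t,2)-t/K,&1\le t\le K,\\
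 \log K,&K\le t\le2,\\
 \log(2K/t),&\max(K,2)\le t\le2K.
 \end{cases}
\]

\subsection{The range $K\le11/4$}

Put
\[
 A_1=\min(\log K,\tfrac12),\qquad A_0=\max\bigl\{0,\min\bigl(1-\tfrac3{2K},\log K-\tfrac12\bigr)\bigr\}.
\]
Then $\Theta_K(t)\ge A_0w(t)+A_1w(t/K)$. On the last interval this follows from $\log(2K/t)\ge1-t/(2K)$. Between the earlier breakpoints, $\Theta_K$ is concave and the right side is linear, so it is enough to compare the values at $1$, $2$ and $K$. Apply \eqref{eq:hankel} at $n$ and at $m$ to get
\[
 \langle\Theta_K\rangle_n\ge h\min\bigl\{\log K,\tfrac32(1-1/K)\bigr\}.
\]
The function $(1-1/K)/\log K$ decreases, and $\frac32\cdot\frac7{11}h>0.349>0.344\log\frac{11}4$. This proves \eqref{eq:target}.

\subsection{The range $11/4\le K<K_2$}

Put
\[
 \Gamma_K(t)=\min(t,1)\mathbf 1_{\{t\le K+1\}},\qquad\tau=\log\frac{2K}{K+1},\qquad P=\frac12\log K+\frac15.
\]
The formula for $\Theta_K$ gives $\Theta_K\ge\tau\Gamma_K+(1-1/K-\tau)w$. In this range $\tau>0.382$, $1-1/K-\tau>1/4$ and $\log K\cdot\log(1+1/K)<1/3$. If $\langle\Gamma_K\rangle_n\ge P$, we therefore have
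\[
 \langle\Theta_K\rangle_n\ge\tau P+\frac h4\ge\frac{\log2}2\log K-\frac16+\frac{0.382}5+\frac h4>0.344\log K.
\]

Suppose then that $\langle\Gamma_K\rangle_n<P$ and that \eqref{eq:target} fails. We derive a contradiction from Lemma~\ref{lem:exit}. Let $Q$, of degree $1\le d\le n$, be the reduced denominator attached to the normal index $n$. Put $X=x+n+m-1$ and $M=m-1$. The sequence $a$ agrees with a solution of the recurrence $Q$ on $[x+n-d,X)$, but not at $X$.

The matrix $(a_{x+i+j})$ with $n-d\le i<n$ and $0\le j<m$ has rank $d$. The mean of the squared norms of the rows of $(Y_{x+i+j})$ is at most $\langle\Gamma_K\rangle_n<P$. Lemmas~\ref{lem:volume} and~\ref{lem:multiple} give
\[
 \bigl(\|\phi_M\|_2/\beta\bigr)^{2(m-d)}\le Cm^2\beta^{2x+2n}(\beta^2P)^d\le(2.74P)^n
\]
if $C_2$ is large. Here we used $(9/7)^4<2.74$ and $(9/7)^2P>1$. So $\|\phi_M\|_2\le\beta\mu$, where $\mu^2=(2.74P)^{1/(K-1)}$.

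With $v=\log K\ge1$, we have
\[
 (4P-\tfrac12)\log(2.74P)\le(4P-\tfrac12)(P+0.01)=v^2+0.57v+0.063<e^v-1.
\]
Since $\log\frac{4P}{4P-1}\ge(4P-\frac12)^{-1}$, it follows that $\mu^2-1<1/(4P-1)$. The inequality has a uniform margin for $K\le K_2$, and it gives $\mu<3/2$.

Put $y=|Y_X|\le1/2$. Then $F[X-M,X)\le P-y^2$, and
\[
 (1-y)^2(4P-1)-(P-y^2)=(1-2y)\bigl((3-2y)P-1\bigr)\ge0.
\]
Hence
\[
 y+\sqrt{(\mu^2-1)F[X-M,X)}\le1-c
\]
for a constant $c>0$. Finally, $\Theta_K\ge1/4$ on $[1,3K/2]$, so the failure of \eqref{eq:target} bounds $F[X-M-1,X+n/4)$ by $2\log K_2$. For large $C_2$ this contradicts Lemma~\ref{lem:exit}, and \eqref{eq:target} is proved.

\end{document}
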